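\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sign}
\DeclareMathOperator{\dist}{dist}

\title{An Approximation Algorithm for Guarding Polyhedral Terrains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A polyhedral terrain is the graph of a piecewise linear function of two variables. Two points see each other if the segment between them never passes below the terrain. The \textsc{Point Guard on Terrain} problem asks for the fewest points of the terrain that together see all of it. We give a deterministic polynomial-time $O(\log n)$-approximation algorithm, where $n$ is the number of vertices. Guards may stand anywhere, every point is seen, and no general position is assumed. The ratio matches the lower bound of Eidenbenz, Stamm and Widmayer up to a constant factor. It also holds for guards on towers, for guards at a fixed altitude, and for guarding the boundary of a polyhedron from its boundary. The proof adapts the local visibility containment that Bonnet and Miltzow used for polygons.
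\end{abstract}

\section{Introduction}

A \emph{polyhedral terrain}, or 2.5D terrain, is the graph of a continuous function on a triangulated convex polygon that is affine on each triangle. Its $n$ vertices have rational coordinates, given in binary. Two points \emph{see} each other if no point of the segment between them is strictly below the terrain. In \textsc{Point Guard on Terrain} we look for a smallest set of points of the terrain, the \emph{guards}, such that every point of the terrain is seen by one of them. We write $\OPT$ for its size.

On the combinatorial side, $\lfloor n/2\rfloor$ vertex guards always suffice~\cite{BSTZ}. On the algorithmic side, Cole and Sharir~\cite{CS} proved NP-hardness in 1989. Eidenbenz, Stamm and Widmayer~\cite{ESW} ruled out the ratio $c\ln n$, for some constant $c>0$, unless $\mathrm{NP}\subseteq\mathrm{DTIME}(n^{O(\log\log n)})$. Their bound holds for guards on the terrain and for guards at a fixed altitude.

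The known positive results change the problem. Eidenbenz~\cite{Eid} obtained the ratio $O(\log n)$ for guards at vertices. He obtained it for guards at a fixed altitude under the extra rule that each triangle is seen entirely by a single guard. Efrat and Har-Peled~\cite{EH} restrict the guards to a finite candidate set. Other work leaves a small fraction of the area unseen, on terrains~\cite{KLMS} and in polygons and infinite range spaces~\cite{Elb1,Elb2}. Continuous guarding of 1.5D terrains, which are polygonal chains, has a PTAS~\cite{FHKS}. For the unrestricted 2.5D problem we know of no earlier polynomial-time algorithm with a polylogarithmic ratio.

The difficulty is that guards and targets both range over a continuum. Already in polygons, exact guarding is $\exists\R$-complete~\cite{AAM}. Bonnet and Miltzow~\cite{BM}, developing an idea of Deshpande et al.~\cite{DKDS}, got around this for polygons in general position. They replace each optimal guard by a constant number of grid points that see everything it sees, and then run the reweighting algorithm of~\cite{EH} on the grid. We carry this plan over to terrains, although the replacement step is false there as it stands.

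\begin{theorem}\label{thm:terrain}
\textsc{Point Guard on Terrain} has a deterministic $O(\log n)$-approximation algorithm that runs in time polynomial in the bit size of the input. The same holds for guards on towers of a given height, for guards at a given altitude above the highest vertex, and for guarding the boundary of a three-dimensional polyhedron by guards on its boundary.
\end{theorem}

The guards we output have real algebraic coordinates, each given by an integer polynomial and an isolating interval.

All four problems are cases of the following one. A \emph{scene} consists of a finite union $S\subset\R^3$ of closed tetrahedra and two finite unions $X,Y\subseteq S$ of closed triangles, all with rational vertices. A point $x$ sees $y$ if the segment $xy$ lies in $S$. A \emph{guard set} is a subset of $X$ that sees all of $Y$.

\begin{theorem}\label{thm:scene}
Given a scene with $n$ tetrahedra and triangles that has a finite guard set, one can compute a guard set of size $O(\OPT\cdot\log(n\cdot\OPT))$ deterministically, in time polynomial in $\OPT$ and the input size.
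\end{theorem}

For a terrain, let $S$ be the region between the terrain and a high ceiling. In each problem of Theorem~\ref{thm:terrain}, a guard at or vertically above a corner of a triangle sees that triangle, so $\OPT=O(n)$. Hence Theorem~\ref{thm:scene} implies Theorem~\ref{thm:terrain}.

Our main technical result says that a fractional solution of low algebraic complexity always exists.

\begin{lemma}[Global Visibility Containment]\label{lem:global}
Suppose that a scene has a guard set of size $k$. Then there is a measure of total mass $O(k)$ on finitely many points of $X$ such that every $y\in Y$ is seen by mass at least $1$. The coordinates of these points are algebraic numbers whose degree and bit size are polynomial in $k$ and the input size.
\end{lemma}

These points need not lie on a grid, so the algorithm of~\cite{EH} does not apply. Our second contribution is an algorithm that competes with all algebraic points of polynomial complexity. It combines reweighting~\cite{Cla,BG,EH} with the decomposition technique of Frank and Tardos~\cite{FT}.

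\paragraph*{Organization.}
Section~\ref{sec:ce} shows why guards cannot be replaced one at a time. Section~\ref{sec:overview} explains the ideas informally. Section~\ref{sec:proofs} contains the proofs and does not depend on these two sections. Section~\ref{sec:conclusion} lists what remains open.

\section{Counterexample}\label{sec:ce}

On a terrain, no bounded number of nearby points can take over the work of one guard.

\begin{example}
Put a guard at the origin, inside a horizontal facet, and a target at $y=(2,0,h)$ for a small $h>0$. Between them build a narrow, steep ridge whose crest follows the V-shaped curve $(1,u,h/2+|u|)$. The segment from $(\xi,\eta,0)$ to $y$ crosses the plane of the crest at $u=\eta/(2-\xi)$ and at height $h(1-\xi)/(2-\xi)$. So a point $(\xi,\eta,0)$ near the origin sees $y$ exactly when $|\eta|\le -h\xi/2$. This is a wedge of angle about $h$ with apex at the origin.

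Now take $m$ copies of the ridge and the target, rotated about the origin, with $h\ll 1/m$. The origin sees all $m$ targets. Every other point near it sees at most one. \qed
\end{example}

We will use that the neighbourhood of each target is seen as well, possibly by other guards. The replacements of those guards can then help.

\section{Proof Overview}\label{sec:overview}

\subsection{Moving the guard instead of the target}
Fix a guard set $x_1,\dots,x_k$, a target $y$ and a direction $v$. For small $\sigma$, some guard $x_i$ sees $y+\sigma v$. We look for a vector $u_i$ such that moving the guard along $u_i$ has the same effect on visibility as moving the target along $v$. Then $x_i+\sigma u_i$ sees $y$, for most scales $\sigma$. The vectors available to a guard must be chosen without knowing $y$.

If $y$ is generic, that is, far from all curves of low complexity, eleven vectors per guard suffice in all cases but one.

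\subsection{Corners}
The exception occurs when $y$ is close to a corner of the region seen by $x_i$, as in the example. Then $x_i\approx\varphi(y)$ for a quadratic birational map $\varphi$, and we need $u_i\approx-D\varphi(y)v$. So all guards with a corner near $y$ must agree on $v$.

We join two guards if they share a corner, and we transport directions along paths of this graph. A path of length $O(\log k)$ gives a map of polynomial degree. If two such maps nearly agree at a generic point, they are identical. Hence transport along short paths is consistent. Each guard listens to the guards around it, with weights that decay exponentially in the distance. This is a fractional form of low-diameter decomposition~\cite{AP,LS,MPX}.

\subsection{The other targets, and the algorithm}
A target that is not generic lies near a curve or a point of low complexity. There we move the target along the curve, or rotate it about the point. The target then has one parameter, and no agreement between guards is needed.

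The algorithm repeatedly finds a poorly seen target and doubles the weight of the points that see it. The cells created in this way could become arbitrarily small~\cite{Elb1}. We therefore first shrink the set of points seeing the target to a set of fixed complexity that keeps all its points of low complexity.

\section{Proofs}\label{sec:proofs}

\subsection{Preliminaries}

\emph{A planar description.}
Place disjoint rational affine copies of the triangles of $X$ in $[0,1]^2$, and do the same for $Y$. From now on $X$ and $Y$ denote these planar sets. The relation ``$x$ sees $y$'' is closed, because $S$ is closed.

\begin{lemma}[Pencils]\label{lem:pencil}
One can compute in polynomial time a set $P$ of $s=n^{O(1)}$ polynomials
\[p(x,y)=\alpha(x)\beta(y)+\alpha'(x)\beta'(y),\qquad x,y\in\R^2,\]
where $\alpha,\alpha',\beta,\beta'$ are rational affine functions, and a polynomial-size Boolean formula in their signs that expresses ``$x\in X$, $y\in Y$ and $x$ sees $y$''. Membership in $Y$ is determined by the signs of those $p\in P$ that do not depend on $x$.
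\end{lemma}

\begin{proof}
Put into $P$ the equations of the sides of the planar triangles. Their signs tell us which triangles contain $x$ and $y$. Fix these two triangles. The homogeneous coordinates $\hat x,\hat y\in\R^4$ of the corresponding points of the scene are then affine functions of $x$ and $y$.

Triangulating the arrangement of the facet planes of $S$ splits the complement of $S$ in a bounding box into $n^{O(1)}$ relatively open rational simplices. The segment meets the simplex with vertices $a_j$ if and only if $\lambda\hat x+\lambda'\hat y=\sum_j\mu_j\hat a_j$ for some $\lambda,\lambda'\ge0$ and $\mu_j>0$. Add the four unit vectors to $\hat x,\hat y$ and the $\hat a_j$. The sign patterns of the linear dependencies among these at most ten vectors are determined by the signs of their $4\times4$ determinants~\cite[Ch.~3]{OM}. Put all these determinants into $P$.

A determinant involving at most one of $\hat x,\hat y$ has the required form. For independent constant vectors $a,b$, the determinant $\det(\hat x,\hat y,a,b)$ is a bilinear form on the two-dimensional space $\R^4/\langle a,b\rangle$. So it has the required form too.
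\end{proof}

If $\alpha$ and $\alpha'$ have exactly one common zero, we call it the \emph{pivot} of $p$. We fix a guard set $x_1,\dots,x_k$, and a number $N\ge2$ that bounds $k$, $s$ and the size of the planar description.

\medskip\noindent\emph{Levels.}
An integer polynomial has \emph{level $a$} if its degree and the bit sizes of its coefficients are at most $N^a$. A set has level $a$ if it is a Boolean combination of sign conditions on polynomials of level $a$, however many. A function has level $a$ if its graph does. A number has level $a$ if it is a root of a nonzero polynomial of level $a$, and a point has level $a$ if its coordinates do.

Levels are constants that never depend on the instance. \emph{Bounded level} means a level determined by the constants fixed earlier in the argument. A \emph{threshold} is a number $2^{-N^c}$ with $c$ constant. A number is \emph{moderate} if its absolute value is at most $2^{N^c}$, again with $c$ determined by the earlier constants.

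We use the following standard results~\cite[Ch.~5, 10, 11, 13, 14]{BPR}. The bounds on degrees and bit sizes in them do not depend on the number of polynomials.

\begin{fact}\label{fact}
Let the number of variables be bounded.
\begin{enumerate}[noitemsep]
\item A set defined from sets of bounded level by a first-order formula has bounded level. So do the projection polynomials and the cells of a cylindrical decomposition for polynomials of bounded level. Both can be computed in time polynomial in the size of the given description and in $N$.
\item A non-empty set of bounded level contains a point of bounded level. If it is finite, all its points have bounded level.
\item A nonzero number of bounded level is moderate, and so is its inverse. Factors of a nonzero polynomial of bounded level have bounded level.
\end{enumerate}
\end{fact}

Given $x\in\R^2$ and a level $b$, consider the points at which every polynomial of level $b$ has the same sign as at $x$. They form a non-empty set of level $b$, which contains a point of bounded level. We call such a point a \emph{$b$-rounding} of $x$. It lies in exactly the same sets of level $b$ as $x$.

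\subsection{Benefit of Generic Targets}

Let $d\in\{1,2\}$. A point $t\in[-1,1]^d$ is \emph{$(a,r)$-generic} if it has distance at least $r$ from the zero set of every nonzero $d$-variate polynomial of level $a$. The next lemma plays the role of the distance bounds in~\cite{BM}.

\begin{lemma}[Distances]\label{lem:dist}
For every level $a$ there is a level $a'$ such that for every threshold $r$ there is a moderate $\Lambda$ with the following property. Let $t$ be $(a',r)$-generic, and let $U$ be the ball of radius $1/\Lambda$ around $t$. Let $f$ be a real function of level $a$ that is defined at $t$. Then $f$ is analytic on $U$, and $f$ and its first two derivatives are bounded by $\Lambda$ there. Moreover, either $f\equiv0$ on $U$ or $|f|\ge1/\Lambda$ on $U$.
\end{lemma}

\begin{proof}
Take a cylindrical decomposition adapted to the graph of $f$ and to the sign of $f$. Let $a'$ bound the level of its projection polynomials, and let $Z$ be the union of the zero sets of all nonzero polynomials of level $a'$. On each component of $\R^d\setminus Z$, the function $f$ is either undefined or analytic with constant sign.

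The set $K$ of points of $[-2,2]^d$ at distance at least $r/2$ from $Z$ is compact and has bounded level. Its parts where $f$ is defined, and where $f\neq0$, are therefore compact too. The maxima of $|f|$ and of the norms of its derivatives on the first part are numbers of bounded level. The minimum of $|f|$ on the second part is a positive number of bounded level. Apply Fact~\ref{fact}, and take $\Lambda\ge2/r$ so that $U\subseteq K$.
\end{proof}

\subsection{Defining Surrounding Points}\label{sec:surround}

The construction depends on a level $a_1$ and a threshold $\theta=2^{-T}$, both chosen in Section~\ref{sec:local}. Put $J=44\,TNk$ and $L=\lceil\log_2k\rceil$. We write $u^\perp$ for $u$ turned by a right angle.

\begin{definition}[Basic vectors]
The \emph{basic vectors} of a guard $x$ are:
\begin{enumerate}[noitemsep]
\item $0$, $\pm(1,0)$ and $\pm(0,1)$;
\item $\pm(x-c)^\perp$, for a pivot $c$ within distance $\theta$ of $x$;
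\item the two unit vectors parallel to a line that passes within distance $\theta$ of $x$ and has an equation with coefficients of level $a_1$;
\item $\pm\nabla h(x)^\perp$, for an irreducible integer polynomial $h$ of level $a_1$ whose zero set passes within distance $\theta$ of $x$.
\end{enumerate}
In each of the last three items we make one arbitrary choice, and we omit the item if there is none. So there are at most $11$ basic vectors.
\end{definition}

For $p,p'\in P$, solve $p(x,y)=p'(x,y)=0$ for $x$ by Cramer's rule. Suppose this gives a rational map $x=\varphi(y)$ whose Jacobian is not identically singular. Then we call $\varphi$ a \emph{corner map}. Differentiating the two equations shows that, at $x=\varphi(y)$ with $D\varphi(y)$ invertible, they are also independent as linear equations in $y$. So Cramer's rule gives a rational inverse $\varphi^{-1}$.

A \emph{letter} is a corner map or the inverse of one. It is \emph{defined} where the denominator in Cramer's rule is nonzero. A \emph{word} is a composition of at most $2L+3$ letters. In homogeneous coordinates a letter consists of three quadratic forms. A word therefore has degree $O(4^L)=O(N^2)$ and bit size $N^{O(1)}$. Thus \emph{all words have bounded level}.

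\begin{definition}[Corner vectors]
Let $H$ be the graph on $\{1,\dots,k\}$ in which $i$ and $i'$ are adjacent if there are corner maps $\varphi,\varphi'$, both defined at some point $z$, with
\[|\varphi(z)-x_i|\le\theta\quad\text{and}\quad|\varphi'(z)-x_{i'}|\le\theta .\]
Fix one such triple for each edge, and label the step from $i$ to $i'$ by $\varphi'\circ\varphi^{-1}$. If $\dist_H(o,i)\le L+1$, let $\psi_{o,i}$ be the composition of the labels along a fixed shortest path from $o$ to $i$. For $m\in\{1,\dots,2N\}$ define the \emph{corner vector}
\[u_{o,i,m}=-D\psi_{o,i}(x_o)\,(1,m)^{\top}.\]
It is $0$ if $\dist_H(o,i)>L+1$ or if $\psi_{o,i}$ is not defined at $x_o$.
\end{definition}

With the convention $2^{-\infty}=0$, put
\[\pi(o,i)=\frac{2^{-\dist_H(o,i)}}{\sum_{o'}2^{-\dist_H(o',i)}} .\]
If $i$ and $i'$ are adjacent, both numerator and denominator differ by a factor of at most $2$. The denominator is at least $1$, and $k2^{-L-1}\le1/2$. Hence
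\begin{equation}\label{eq:pi}
\pi(o,i')\ge\tfrac14\pi(o,i)\ \text{ for adjacent } i,i',
\qquad\sum_{o:\ \dist_H(o,i)\le L}\pi(o,i)\ge\tfrac12 .
\end{equation}

\begin{definition}[Surrounding points]
For each guard $x_i$ and each $j\in\{1,\dots,J\}$, take
\begin{itemize}[noitemsep]
\item the point $x_i+2^{-j}u$ with weight $1/J$, for each basic vector $u$ of $x_i$, and
\item the point $x_i+2^{-j}u_{o,i,m}$ with weight $\pi(o,i)/(2NJ)$, for each $o$ and $m$.
\end{itemize}
We keep points with different indices apart even if they coincide. The total weight is at most $12k$.
\end{definition}

\subsection{Local Visibility Containment}\label{sec:local}

We treat targets with two parameters and with one parameter together. For $d=2$, the only \emph{test family} is $\Q=P$, and we write $t$ for $y$. For $d=1$, a test family of level $a$ is a set $\Q$ of at most $2N$ functions
\[q(x,t)=\alpha(x)\beta(t)+\alpha'(x)\beta'(t).\]
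Here $(\alpha,\alpha')$ comes from some $p\in P$, and $\beta,\beta'\colon\R\to\R$ have level $a$.

\begin{lemma}[Local Visibility Containment]\label{lem:local}
For every level $a$ there is a level $a'$ such that the following holds for every threshold $r$. There are a threshold $r'$ and a measure $\mu$ of mass at most $12k$, on finitely many points of bounded level, such that for every test family $\Q$ of level $a$ and every $(a',r)$-generic $t$ there is a ball $U$ around $t$ with these properties.
\begin{enumerate}[noitemsep]
\item Each $q\in\Q$ that does not depend on $x$ either vanishes on $U$, or has constant sign and absolute value at least $r'$ on $U$.
\item Let $\iota\colon U\to\{1,\dots,k\}$ be any map. Then points $z$ of total mass at least $1/32$ have some $t'\in U$ with
\[\sgn q(z,t)=\sgn q(x_{\iota(t')},t')\qquad\text{for all }q\in\Q .\]
For these $z$, each $q(z,t)$ is zero or has absolute value at least $r'$.
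\end{enumerate}
\end{lemma}

Note that $\mu$ depends on neither $t$ nor $\Q$. The rest of this section proves the lemma.

\paragraph*{Order of the constants.}
The level $a_1$ will depend only on $a$. Every auxiliary function of $t$ below is defined from a bounded number of coefficients of tests, words, and objects of level $a_1$. So one level bounds them all. We apply Lemma~\ref{lem:dist} to that level and obtain $a'$. Given $r$, we then obtain $\Lambda$ and $U$. Property~1 follows at once.

We write $A\lesssim B$ or $A=O(B)$ to hide a moderate factor that does not depend on $\theta$, $t$ or $\Q$. A product of $O(L)$ such factors is still moderate. We choose $\theta$ last, so small that all hidden factors are much smaller than $1/\theta$.

\paragraph*{Lines.}
On $\R^2\times U$, each test is identically zero, or it is a nowhere vanishing continuous function of $t$ times a function $g$ of one of two kinds:
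\begin{itemize}[noitemsep]
\item \emph{fixed}: $g=g(x)$ is affine;
\item \emph{moving}: $g=\alpha(x)-f(t)\alpha'(x)$, where $\alpha,\alpha'$ are linearly independent and $|\nabla f|\gtrsim1$.
\end{itemize}
This is clear if $\alpha,\alpha'$ are dependent or if $\beta\equiv0$ on $U$. Otherwise put $f=-\beta'/\beta$ and apply Lemma~\ref{lem:dist} to $|\nabla f|^2$. The values that $f$ takes on open sets form a finite set whose level depends only on $a$. So we can choose $a_1$ to bound the level of the coefficients of every fixed $g$.

We discard constant $g$. For the others $1\lesssim|\nabla_xg|\lesssim1$, and we call $g$, or its zero set in $x$, a \emph{line}. Two lines that coincide at $t$ coincide throughout $U$, by Lemma~\ref{lem:dist}, and we keep only one of them. The signs of the remaining lines determine the signs of all tests on $\R^2\times U$. For a moving line,
\[\nabla_tg(x,t)=-\alpha'(x)\nabla f(t).\]

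A \emph{vertex} is the crossing point of two lines or the pivot of a moving line. We view it as a function $\varphi\colon U\to\R^2$. Lemma~\ref{lem:dist}, applied to the relevant determinants and distances, gives the following.
\begin{itemize}[noitemsep]
\item Two lines are parallel at distance $\gtrsim1$, or they cross at an angle $\gtrsim1$.
\item A vertex lies on a given line throughout $U$, or it has distance $\gtrsim1$ from it. Distinct vertices have distance $\gtrsim1$.
\item The rank of $D\varphi$ is constant on $U$. We call it the \emph{rank} of the vertex.
\end{itemize}
Let $\varphi$ have rank $1$. Then $\varphi(U)$ lies in the set of values that the formula for $\varphi$ takes where its derivative has rank at most $1$. This set has empty interior, by Sard's theorem, and its level depends only on $a$. Since $\varphi$ is analytic, some irreducible polynomial of such a level vanishes on $\varphi(U)$. We choose $a_1$ to bound this level too.

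Call $v\in\R^d$ \emph{admissible} if $|v|\lesssim1$ and $|\nabla f(t)\cdot v|\gtrsim1$ for every moving line.

\begin{definition}[Imitation]
A vector $u$ \emph{imitates} $v$ at $x$ if every line $g$ satisfies one of the following.
\begin{enumerate}[label=(\roman*),noitemsep]
\item The value $g(x+\sigma u,t')$ is the same for all $\sigma\in\R$ and $t'\in U$.
\item $|g(x,t)|\ge\theta^3\rho$.
\item The numbers $A=\nabla_xg(x,t)\cdot u$ and $B=\nabla_tg(x,t)\cdot v$ have the same sign, and $|A|,|B|\ge\theta^3\rho$.
\end{enumerate}
In (ii) and (iii), $\rho>0$ may depend on $g$. It must satisfy $|u|\lesssim\rho$, and also $|\alpha'(x)|\lesssim\rho$ if $g$ is moving.
\end{definition}

\begin{lemma}[Few Bad Scales]\label{lem:scales}
Let $u$ imitate an admissible $v$ at $x$. For all but $22\,TN$ integers $j\ge1$, the step $\sigma=2^{-j}$ satisfies $t+\sigma v\in U$ and
\[\sgn q(x+\sigma u,t'')=\sgn q(x,t+\sigma v)\qquad\text{for all $q\in\Q$ and all $t''$ with }|t''-t|\le\sigma^2 .\]
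\end{lemma}

\begin{proof}
Discard all $j<5T$, so that $\sigma\le\theta^5$ and both $t''$ and $t+\sigma v$ lie in $U$. Lines of type (i) cause no problem. For any other line,
\[g(x+\sigma u,t'')=g(x,t)+\sigma A+O(\sigma^2\rho),\qquad g(x,t+\sigma v)=g(x,t)+\sigma B+O(\sigma^2\rho),\]
with $|A|,|B|\lesssim\rho$. So both increments have absolute value at most $\sigma\rho/\theta$. In case (ii), neither changes the sign.

In case (iii), the increments have the same sign, and their absolute values lie in $[\theta^4\sigma\rho,\ \sigma\rho/\theta]$. The two resulting signs agree unless $|g(x,t)|$ lies in this interval too. That happens for at most $5T+1$ values of $j$. In total we lose at most $5T+2N(5T+1)\le22\,TN$ values.
\end{proof}

\begin{lemma}[Choosing a Vector]\label{lem:basic}
Let $v$ be admissible and let $x$ be a guard. If $x$ is within distance $\theta$ of a vertex $\varphi(t)$ of rank $2$, then every $u=-D\varphi(t)v+O(\theta)$ imitates $v$ at $x$. Otherwise some basic vector of $x$ imitates $v$ at $x$.
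\end{lemma}

\begin{proof}
All vectors we use have length $\lesssim1$. So every line at distance at least $\theta^2$ from $x$ satisfies (ii) with $\rho=1$. If $x$ is within $\theta$ of a vertex, this includes all lines that miss the vertex.

\emph{Case 1: no vertex is within distance $\theta$.}
At most one line is within $\theta^2$ of $x$. If there is none, or if it is fixed, take $u=0$. Suppose it is moving. Then $|\alpha'(x)|\ge\theta^2$. Indeed, otherwise both $\alpha(x)$ and $\alpha'(x)$ are $O(\theta^2)$. As $\alpha,\alpha'$ are independent and have bounded level, they then have a pivot at distance $O(\theta^2)$ from $x$, a contradiction. Hence $|B|\gtrsim\theta^2$. One of $\pm(1,0),\pm(0,1)$ gives $A$ the sign of $B$ with $|A|\gtrsim1$. So (iii) holds with $\rho=1$.

\emph{Case 2: $x$ is within $\theta$ of a vertex $c$ of rank $0$.}
A moving line through $c$ has $\alpha(c)=f\alpha'(c)$ with $f$ not constant, so $c$ is its pivot. If $x=c$, then $u=0$ gives (i) for all lines through $c$.

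Otherwise put $\rho=|x-c|$. We will have $|u|\le\rho$, and $|\alpha'(x)|\lesssim\rho$ for every moving line through $c$. At most one line through $c$ is within $\theta\rho$ of $x$, and the others satisfy (ii). If there is no such line, or if it is fixed, take $u=0$. Suppose it is moving. From $\max(|\alpha(x)|,|\alpha'(x)|)\gtrsim\rho$ and $|g(x,t)|\lesssim\theta\rho$ we get $|\alpha'(x)|\gtrsim\rho$, and so $|B|\gtrsim\rho$. Distinct pivots have distance $\gtrsim1$, so $\pm(x-c)^\perp$ are basic vectors. They are nearly normal to the line, so $|A|\gtrsim\rho$. One of them gives (iii).

\emph{Case 3: $x$ is within $\theta$ of a vertex $\varphi(t)$ of positive rank.}
Put $u_0=-D\varphi(t)v$. For a line $g$ through the vertex, differentiating $g(\varphi(t'),t')=0$ gives
\[\nabla_xg\cdot u_0=\nabla_tg(\varphi(t),t)\cdot v=:B_0 .\]
Let $g$ be moving. Then $\alpha'\circ\varphi\not\equiv0$, since otherwise $\varphi$ would be the pivot of $g$ and have rank $0$. By Lemma~\ref{lem:dist} and admissibility, $|B_0|\gtrsim1$. Also $B=B_0+O(\theta)$. Therefore every
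\begin{equation}\label{eq:u}
u=\lambda u_0+O(\theta)\qquad\text{with }1\lesssim\lambda\lesssim1
\end{equation}
satisfies (iii), with $\rho=1$, for all moving lines through the vertex. There is at least one such line, so $|u_0|\gtrsim1$. A vertex of rank $2$ lies on no fixed line, which proves the first statement. It remains to treat rank $1$.

Suppose a fixed line passes through the vertex. It contains the infinite set $\varphi(U)$, so it is unique, and it is a candidate in item~3 of the basic vectors. The equation of the line actually chosen there is $O(\theta)$ at $\varphi(t)$. By Lemma~\ref{lem:dist} it vanishes on $\varphi(U)$, so the two lines are equal. One of the two unit vectors along this line satisfies~\eqref{eq:u}, and it gives (i) for the fixed line.

Suppose no fixed line passes through the vertex. By the choice of $a_1$, some polynomial $h$ was chosen in item~4. Again $h(\varphi(t))=O(\theta)$, so $h$ vanishes on $\varphi(U)$ and $\nabla h(\varphi(t))\cdot u_0=0$. An irreducible curve has finitely many singular points. Hence $\nabla h\circ\varphi\not\equiv0$, and Lemma~\ref{lem:dist} gives $|\nabla h(\varphi(t))|\gtrsim1$. One of $\pm\nabla h(x)^\perp$ therefore satisfies~\eqref{eq:u}.
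\end{proof}

Let $I$ be the set of indices $i$ such that $x_i$ is within distance $\theta$ of a vertex $\varphi_i(t)$ of rank $2$. It is empty if $d=1$. If $d=2$, each $\varphi_i$ is a corner map. Taking $z=t$ shows that $I$ is a clique of $H$.

\begin{lemma}[Agreement at a Corner]\label{lem:corner}
Let $i_0\in I$ and $\dist_H(o,i_0)\le L$. For at least $N$ values of $m$ there is one admissible $v$ such that $u_{o,i,m}$ imitates $v$ at $x_i$ for all $i\in I$.
\end{lemma}

\begin{proof}
Let $w$ be a word. The denominator of a letter, composed with $w$, is a nonzero rational function. By Lemma~\ref{lem:dist} it has absolute value $\gtrsim1$ at $t$. So every letter is defined on a ball of radius $\gtrsim1$ around $w(t)$, and its first two derivatives are $\lesssim1$ there.

Let $i\in I$, so that $\dist_H(o,i)\le L+1$. We walk along the fixed path backwards, from $i$ to $o$, starting with $x_i=\varphi_i(t)+O(\theta)$. Consider an edge whose triple satisfies $|\varphi(z)-x_l|\le\theta$ and $|\varphi'(z)-x_{l'}|\le\theta$, and suppose that $x_{l'}=w(t)+O(\theta)$. Then
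\[z=\varphi'^{-1}(w(t))+O(\theta)\qquad\text{and}\qquad x_l=\varphi(\varphi'^{-1}(w(t)))+O(\theta).\]
Each step multiplies the error by a moderate factor, and there are at most $L+1$ steps. Hence
\[x_o=w_i(t)+O(\theta),\qquad\text{where } w_i=\psi_{o,i}^{-1}\circ\varphi_i\text{ is a word.}\]
In particular $|w_i(t)-w_{i_0}(t)|=O(\theta)$. By Lemma~\ref{lem:dist}, the words $w_i$ and $w_{i_0}$ agree on $U$. Call this common map $w$.

If we evaluate $\psi_{o,i}$ at $x_o$ letter by letter, we stay within $O(\theta)$ of the points met on the way back. So $\psi_{o,i}$ is defined at $x_o$. Since $\psi_{o,i}\circ w=\varphi_i$, the chain rule gives
\[D\psi_{o,i}(x_o)=D\varphi_i(t)\,Dw(t)^{-1}+O(\theta).\]
Here $|\det Dw(t)|\gtrsim1$, because $w$ is birational.

Put $v=Dw(t)^{-1}(1,m)^\top$, which does not depend on $i$. Then $u_{o,i,m}=-D\varphi_i(t)v+O(\theta)$. There are at most $N$ moving lines. For each of them, $\nabla f(t)\cdot v$ vanishes for at most one $m$, and otherwise it has absolute value $\gtrsim1$ by Lemma~\ref{lem:dist}. So $v$ is admissible for at least $N$ values of $m$, and Lemma~\ref{lem:basic} applies.
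\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
Call a surrounding point $x'$ \emph{useful} if there is a $t'\in U$ such that $\sgn q(x',t'')=\sgn q(x_{\iota(t')},t')$ for all $q\in\Q$ and all $t''$ with $|t''-t|\le4^{-J}$.

Suppose $v$ is admissible and each guard $x_i$ has a vector $u_i$ that imitates it. By Lemma~\ref{lem:scales}, at least $J-22\,TNk=J/2$ values $j\le J$ are good for all guards at once. For such a $j$, put $t'=t+2^{-j}v$ and $i=\iota(t')$. Then $x_i+2^{-j}u_i$ is useful.

If $I$ is empty, take $v=1$ when $d=1$, and an admissible $v=(1,m)$ when $d=2$. The latter exists by the counting argument in Lemma~\ref{lem:corner}. Basic vectors then give useful points of weight at least $1/2$.

Otherwise fix $i_0\in I$. Consider the triples $(o,m,j)$ in which $\dist_H(o,i_0)\le L$, the value $m$ is as in Lemma~\ref{lem:corner}, and $j$ is good for the resulting $v$. Here the guards in $I$ use $u_{o,i,m}$ and the others use basic vectors. Give each triple the weight $\pi(o,i_0)/(2NJ)$. By~\eqref{eq:pi}, the triples have total weight at least $1/8$.

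Each triple yields a useful point. A point that comes from a corner vector is produced by only one triple, and by~\eqref{eq:pi} it has at least a quarter of that triple's weight. A point that comes from a basic vector has weight $1/J$, which is at least the total weight of all triples with its value of $j$. So the useful points have weight at least $1/32$.

Finally we round. Let $K$ be a closed dyadic cube of side $4^{-J}/2$ that contains $t$. The set of $x$ for which $q(x,\cdot)$ has a prescribed sign on all of $K$ has a bounded level $b$, independent of $t$ and $\Q$. Let $\mu$ be obtained by replacing every surrounding point with a $b$-rounding. If $z$ replaces a useful point, then each $q(z,\cdot)$ has the required sign on all of $K$. If this sign is not zero, the minimum of $|q(z,\cdot)|$ on $K$ is a positive number of bounded level. This gives $r'$.
\end{proof}

\subsection{Global Visibility Containment}

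A subset of $Y$ is \emph{cheap} if some measure of mass $O(k)$, on finitely many points of $X$ of bounded level, sees each of its points with mass at least $1$. We must show that $Y$ is cheap. We use throughout that visibility is determined by the signs of $P$. The \emph{leading sign} of a tuple is the sign of its first nonzero entry, or $0$ if there is none.

\begin{lemma}[Generic Targets]\label{lem:bulk}
There is a level $a'$ such that, for every threshold $r$, the $(a',r)$-generic points of $Y$ form a cheap set.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:local} with $d=2$ and $t=y$. By property~1, $U\subseteq Y$. Let $x_{\iota(t')}$ be a guard that sees $t'$. By property~2, the measure $32\mu$ restricted to $X$ sees $y$ with mass at least $1$.
\end{proof}

\begin{lemma}[Strips]\label{lem:strip}
For every level $a$ there is a level $a'$ such that, for every threshold $r$, there is a threshold $r^*$ that makes the following set cheap. It consists of all $y\in Y$ of the form $\gamma(t)+\eps\delta(t)$, where $\gamma,\delta\colon\R\to\R^2$ have level $a$, the number $t$ is $(a',r)$-generic, and $0\le\eps\le r^*$.
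\end{lemma}

\begin{proof}
We may assume $\eps>0$, as otherwise we replace $\delta$ by $0$. Since $p\in P$ is affine in $y$, we can write
\[p(x,\gamma(t)+\eps\delta(t))=q_p(x,t)+\eps\,q_p'(x,t).\]
The functions $q_p,q'_p$ form a test family of bounded level. Apply Lemma~\ref{lem:local} with $d=1$.

For $t'\in U$, let $y(t')=\gamma(t')+\eps'\delta(t')$, with $\eps'>0$ so small that $\sgn p(x_i,y(t'))$ is the leading sign of $(q_p(x_i,t'),q'_p(x_i,t'))$ for all $p$ and $i$. By property~1, if $r^*$ is small enough, the polynomials that do not depend on $x$ have the same signs at $y(t')$ as at $y$. So $y(t')\in Y$, and we let $x_{\iota(t')}$ be a guard that sees it.

Let $z$ and $t'$ be as in property~2. Each $q_p(z,t)$ is zero or has absolute value at least $r'$, and each $q'_p(z,t)$ is moderate. So for small enough $r^*$, the sign of $p(z,y)$ is the leading sign of $(q_p(z,t),q_p'(z,t))$. This equals $\sgn p(x_{\iota(t')},y(t'))$. Hence $z$ sees $y$.
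\end{proof}

\begin{lemma}[Tips]\label{lem:tip}
For every level $a$ there is a threshold $r$ that makes the following set cheap. It consists of all $y\in Y$ of the form $y_0+\eps_1w_1+\eps_1\eps_2w_2$, where $y_0,w_1,w_2\in\R^2$ have level $a$ and $0\le\eps_1,\eps_2\le r$.
\end{lemma}

\begin{proof}
Replacing vectors by $0$ if necessary, assume $\eps_1,\eps_2>0$. Write
\[p(x,y)=p_0(x)+\eps_1p_1(x)+\eps_1\eps_2p_2(x).\]
The $p_l$ are affine, with coefficients of bounded level. Let $z_i$ be a rounding of $x_i$ at a level high enough to preserve the signs of all possible $p_l$. The nonzero values $p_l(z_i)$ and their inverses are moderate. So for small enough $r$, the sign of $p(z_i,y)$ is the leading sign of $(p_0,p_1,p_2)$ at $z_i$, and hence at $x_i$.

Now decrease $\eps_1$ and $\eps_2$ until this leading sign is also the sign of $p(x_i,y')$ for all $p$ and $i$, where $y'$ is the resulting target. The polynomials that do not depend on $x$ keep their signs, so $y'\in Y$. Some $x_i$ sees $y'$, and then $z_i$ sees $y$.
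\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:global}]
We first fix the levels. Let $a'$ be given by Lemma~\ref{lem:bulk}. Inside $[-1,2]^2$, the zero set of a nonzero polynomial of level $a'$ is covered by finitely many curves $\gamma(t)=(t,f(t))$ or $\gamma(t)=(f(t),t)$, where $f\colon\R\to\R$ is $1$-Lipschitz and has bounded level. To see this, decompose the zero set of each irreducible factor $h$ cylindrically, according to the signs of $\partial_1h$, $\partial_2h$ and $\partial_1h\pm\partial_2h$. Each resulting point or arc is a $1$-Lipschitz graph over one of the axes, and we extend it by constants.

Apply Lemma~\ref{lem:strip} to these curves, with $\delta$ a signed coordinate vector, and let $a''$ be the genericity level it gives. Call $\gamma(t_0)$ \emph{special} if $t_0$ has level $a''$. Special points have bounded level. Apply Lemma~\ref{lem:strip} again, with $\gamma$ constantly equal to a special point and $\delta(t)\in\{\pm(1,t),\pm(t,1)\}$. Let $a'''$ be the genericity level it gives.

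We now fix the thresholds, in the opposite order.
\begin{enumerate}
\item Let $r_0$ be given by Lemma~\ref{lem:tip}, for a level that bounds the special points and the vectors $\delta(t_0)$ with $t_0$ of level $a'''$.
\item Let $r_1\le r_0$ be given by the second application of Lemma~\ref{lem:strip}, for $(a''',r_0)$-generic $t$.
\item Let $r_2\le r_1/2$ be given by the first application, for $(a'',r_1/4)$-generic $t$.
\item Apply Lemma~\ref{lem:bulk} to the $(a',r_2/2)$-generic points.
\end{enumerate}
In the last two steps we use a threshold below the stated radius, which only enlarges the cheap set. We claim that the four cheap sets cover $Y$.

Let $y\in Y$ be outside the fourth set. Then $y$ is within $r_2/2$ of one of the curves. So $y=\gamma(t)+\eps\delta$, where $t$ is a coordinate of $y$, the vector $\delta$ is a signed coordinate vector, and $0\le\eps\le r_2$.

If $y$ is also outside the third set, then $t$ is within $r_1/4$ of a number of level $a''$. Hence $y$ is within $r_1$ of a special point $y_0$. Write $y=y_0+\eps_1\delta(\bar t)$ with $\delta(\bar t)\in\{\pm(1,\bar t),\pm(\bar t,1)\}$, $|\bar t|\le1$ and $0\le\eps_1\le r_1$.

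If $y$ is outside the second set as well, then $\bar t=t_0\pm\eps_2$ with $t_0$ of level $a'''$ and $0\le\eps_2\le r_0$. Thus $y=y_0+\eps_1\delta(t_0)+\eps_1\eps_2w_2$ for a signed coordinate vector $w_2$, and $y$ lies in the first set.

The sum of the four measures proves the lemma.
\end{proof}

\subsection{Rounding the Targets}

From now on, $b$ is an absolute level for which Lemma~\ref{lem:global} holds, and $\mu^*$ is the measure it provides. Its mass is at most $\tau=Ck$, for an absolute constant $C$. Let $R_y\subseteq X$ be the set of points that see $y$.

\begin{lemma}[Simple Ranges]\label{lem:range}
Given a rational $y\in Y$, one can compute in polynomial time a set $D(y)\subseteq R_y$ that contains every point of $R_y$ of level $b$. It is described by $N^{O(1)}$ polynomials of bounded level. These two bounds do not depend on the bit size of $y$.
\end{lemma}

\begin{proof}
The region seen by a point of level $b$ has a bounded level $b'$. Let $\mathbf m(y)\in\mathbb{Q}^M$ list the monomials in $y$ of degree at most $N^{b'}$, and put $G=M2^{N^{b'}}+1$. We decompose $\mathbf m(y)$ following Frank and Tardos~\cite{FT}.

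Given a rational vector $\mathbf w$ with $\|\mathbf w\|_\infty=1$, the LLL algorithm~\cite[(1.39)]{LLL} finds in polynomial time an integer $1\le q\le2^{M^2}G^M$ and an integer vector $\mathbf v$ with $\|q\mathbf w-\mathbf v\|_\infty\le1/G$. Start with $\mathbf w_1=\mathbf m(y)$. While $\mathbf w_i\ne0$, apply this to $\mathbf w_i/\|\mathbf w_i\|_\infty$, obtain $q_i$ and $\mathbf v_i$, and put
\[\lambda_i=\|\mathbf w_i\|_\infty/q_i,\qquad\mathbf w_{i+1}=\mathbf w_i-\lambda_i\mathbf v_i .\]
The vector $\mathbf v_i$ vanishes wherever $\mathbf w_i$ does. In a coordinate where $|\mathbf w_i|$ is largest, $\mathbf v_i$ is nonzero and $\mathbf w_{i+1}$ is zero. So there are at most $M$ steps, and the $\mathbf v_i$ are linearly independent. Their entries have $N^{O(1)}$ bits. By construction, $\mathbf m(y)$ lies in the cone
\[\mathcal C=\Big\{\sum_i\kappa_i\mathbf v_i\ :\ \kappa_i>0\ \text{ and }\ \Big\|\sum_{j>i}\kappa_j\mathbf v_j\Big\|_\infty\le\kappa_i/G\ \text{ for all }i\Big\}.\]
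By Cramer's rule, $\mathcal C$ is described by $N^{O(1)}$ linear conditions with coefficients of $N^{O(1)}$ bits.

Let $\mathbf c$ be an integer vector with $\|\mathbf c\|_1<G$. At every point of $\mathcal C$, the linear form $\mathbf c$ has the leading sign of $(\mathbf c\cdot\mathbf v_1,\mathbf c\cdot\mathbf v_2,\dots)$. So every polynomial of level $b'$ has constant sign on $E=\{y':\mathbf m(y')\in\mathcal C\}$, and $y\in E$. Hence a point of level $b$ that sees $y$ sees all of $E$.

Let $D(y)$ be the set of points that see all of $E$. It is computed by quantifier elimination in four variables.
\end{proof}

\subsection{The Algorithm}

Put $\eps=1/(6\tau)$. We maintain a family of polynomials of bounded level and the standard cylindrical decomposition of $[0,1]^2$ for it. Initially the family consists of the sides of the square. Adding polynomials refines the decomposition.

Each cell $\Delta$ carries a measure $\lambda_\Delta$. It is area for a two-dimensional cell, length for a vertical segment, length of the horizontal projection for any other arc, and unit mass for a point. Write $|\Delta|\le1$ for its total mass. A non-empty open set of bounded level contains a square, or an interval, whose side has bounded level. So Fact~\ref{fact} gives
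\begin{equation}\label{eq:size}
|\Delta|\ge2^{-N^{O(1)}},
\end{equation}
however many polynomials the family contains.

Each cell also has a \emph{density}, initially $1$. Let $\omega$ be the sum of the measures $\lambda_\Delta$ multiplied by their densities, and let $W$ be its total mass.

\begin{lemma}[Sampling]\label{lem:sample}
One can compute in polynomial time a finite set $Q$ of algebraic points with rational weights, of total weight $|Q|\le4W$, such that $Q(R_y)\ge\omega(R_y)-\eps W/2$ for every $y\in Y$.
\end{lemma}

\begin{proof}
It suffices to treat one measure $\lambda_\Delta$. The set $R_y$ is a union of faces of an arrangement of at most $N$ lines. We cut $\Delta$ into connected pieces and put one point into each. Its weight is between one and four times the measure of the piece. We must ensure that the pieces lying partly in $R_y$, and anything we discard, have measure at most $\eps|\Delta|/2$.

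A point needs no cutting. A one-dimensional cell meets $R_y$ in $N^{O(1)}$ intervals, so a large enough polynomial number of pieces of equal measure suffices.

Let $\Delta=\{(\xi,\eta):\xi_0<\xi<\xi_1,\ f(\xi)<\eta<g(\xi)\}$. By~\eqref{eq:size}, we may discard the part where $g-f$ is below a suitable threshold, losing area at most $\eps|\Delta|/4$. Cut the rest into $N^{O(1)}$ vertical slabs, in each of which $g-f$ stays between two consecutive powers of $2$. Cut each slab into $m^2$ boxes, using equally spaced vertical lines and the curves $f+\frac im(g-f)$. The areas of these boxes differ by a factor of at most $2$.

Each of the curves meets a line in $N^{O(1)}$ components, with a bound independent of $m$. So $N$ lines meet at most $mN^{O(1)}$ boxes. For a large enough polynomial $m$, these boxes make up at most an $\eps/4$ fraction of the slab.
\end{proof}

One \emph{round} of the algorithm has the following steps.
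\begin{enumerate}
\item Compute $Q$ and the arrangement of the lines $p(x,\cdot)=0$, for $x\in Q$ and $p\in P$. Pick a rational point $y$ in each two-dimensional face contained in $Y$.
\item If $Q(R_y)\ge\eps|Q|/8$ for all these $y$, stop.
\item Otherwise take a violating $y$. Add the polynomials of $D(y)$ to the family and refine the decomposition. A new cell inherits the density of the old cell containing it if both have the same dimension, and gets density $1$ otherwise.
\item Double the density of every cell contained in $D(y)$.
\end{enumerate}
Every computation in step~1 involves a bounded number of algebraic points at a time. So a round takes time polynomial in $N$ and the number of earlier rounds.

\begin{lemma}[Few Rounds]\label{lem:rounds}
If there is a guard set of size $k$, the algorithm stops after $N^{O(1)}$ rounds.
\end{lemma}

\begin{proof}
Suppose it completes $\ell$ rounds. There are never more than $F=(N\ell)^{O(1)}$ cells. The target chosen in step~3 satisfies $Q(R_y)<\eps W/2$, so $\omega(R_y)<\eps W$ by Lemma~\ref{lem:sample}. Refinement preserves the old measure and adds mass at most $F$. Since $D(y)\subseteq R_y$, a round turns $W$ into at most $(1+\eps)W+2F$. So at all times
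\[W\le(2\ell+1)F(1+\eps)^\ell\le(2\ell+1)F\cdot2^{\ell/(4\tau)} .\]

By Lemmas~\ref{lem:global} and~\ref{lem:range}, every set $D(y)$ has $\mu^*$-mass at least $1$. So some point $x$ lies in $D(y)$ in at least $\ell/\tau$ rounds. The density of the cell containing $x$ is reset only when the dimension of this cell drops, which happens at most twice. At some time this density is therefore at least $2^{\ell/(3\tau)}$. By~\eqref{eq:size}, at that time $W\ge2^{\ell/(3\tau)-N^{O(1)}}$.

Comparing the two bounds gives $\ell/(12\tau)\le N^{O(1)}+O(\log(N\ell))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:scene}]
Run the algorithm for $k=1,2,\dots$, aborting each run that exceeds the bound of Lemma~\ref{lem:rounds}. Some run with $k\le\OPT$ stops. We then have an explicit set system on $Q$, with one set $R_y\cap Q$ for each two-dimensional face in $Y$. Each set carries at least a $1/(48\tau)$ fraction of the weight. Any hitting set sees all these faces. Its points in $X$ then see all of $Y$, because visibility is closed and the faces are dense in $Y$.

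We find a small hitting set by the standard halving method~\cite[Ch.~4]{Cha}. Replace the weights by a multiset of polynomial size, a power of two, in which each set has a fraction of at least $1/(96\tau)$. On any $m$ points the system induces $O((ms)^2)$ distinct sets, since the points define at most $ms$ lines. The method of conditional expectations therefore halves a multiset of size $m$ in polynomial time, while changing every fraction by $O(\sqrt{\log(ms)/m})$.

These changes grow geometrically. So we can halve down to size $(\tau s)^{O(1)}$ and keep all fractions above $1/(192\tau)$. Only $(\tau s)^{O(1)}$ distinct sets remain, and the greedy algorithm hits them all with $O(\tau\log(\tau s))=O(\OPT\cdot\log(n\cdot\OPT))$ points.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

Together with the lower bound of~\cite{ESW}, and under its complexity assumption, Theorem~\ref{thm:terrain} shows that the best polynomial-time ratio for \textsc{Point Guard on Terrain} is $\Theta(\log n)$. The same is true for guards at a fixed altitude. The exponent of our running time is large, and we have not tried to reduce it.

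Our guards may be irrational. We do not know whether rational guards can always achieve a logarithmic ratio on terrains.

We also do not settle the art gallery problem for the interior of a general polyhedron. Lemma~\ref{lem:corner} uses that guards and targets both range over surfaces, so that a corner determines its guard and the guard determines the corner. With three degrees of freedom on either side this fails, and another way to make the guards agree is needed.

\end{document}
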